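# Linear optimization from membership queries: matching upper and lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K\subset\mathbb R^n$ be a convex body that contains the unit ball, lies in the ball of radius $\kappa$, and is given by a membership oracle. We show that the randomized query complexity of maximizing a linear function over $K$ to relative error $\varepsilon$ is $\Theta(n^2\log(\kappa/\varepsilon))$, provided $\kappa\ge24$ and $n^{1/2+\Omega(1)}\le\kappa/\varepsilon\le2^n$. For the problem on which Vempala recently proved the lower bound $\Omega(n^2/\log^2n)$, the complexity is therefore $\Theta(n^2\log n)$. We also prove $\Omega(n^2\log\kappa)$ lower bounds for uniform sampling and volume estimation when $\kappa\ge n^{1/2+\Omega(1)}$.

## 1. Introduction

Let $B^d$ be the Euclidean unit ball in $\mathbb R^d$, and write $B=B^n$. Let $\mathcal K(n,\kappa)$ be the class of convex bodies with $B\subseteq K\subseteq\kappa B$. For a unit vector $c$, put $\mathrm{OPT}=\max_{x\in K}\langle c,x\rangle$.

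Consider randomized algorithms that, for every $K\in\mathcal K(n,\kappa)$ and every $c$, output a number in $[(1-\varepsilon)\mathrm{OPT},\mathrm{OPT}]$ with probability at least $2/3$. Let $\mathsf Q(n,\kappa,\varepsilon)$ be the least worst-case expected number of membership queries of such an algorithm.

### Previous results

**Lower bounds.**

- Vempala [V] proved $\mathsf Q(n,Cn^{3/2},1/2)=\Omega(n^2/\log^2n)$. He obtained the same bound for additive error $n$, uniform sampling and volume estimation.
- For volume, Rademacher and Vempala [RV] had proved $\Omega(n^2/\log n)$.
- For minimizing a convex function from exact values, $\Omega(n^2/\log n)$ was proved by Kerger [K] for deterministic algorithms and by Zhang, Zhang, Qi and Lin [ZZQL] for randomized ones. Passing to the epigraph gives the same bound for finding a near-optimal point from membership queries.

None of these bounds grows with $\log(\kappa/\varepsilon)$. Lower bounds for related but different problems include the adversary bounds for feasibility with binary separation oracles [BKM] and the nearly cubic bound for isotropic rounding [LPST].

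**Upper bounds.** Lee, Sidford and Vempala [LSV] use $O(n^2\log^{O(1)}(n\kappa/\varepsilon))$ membership queries. The explicit bounds in neighbouring models have two logarithms. Protasov [P] uses $O(n^2\log n\log(1/\varepsilon))$ exact function values. Basu, Jiang, Kerger and Molinaro [BJKM] use $n^2$ times a squared logarithm of sign queries to separating hyperplanes.

### New results

**Theorem 1 (lower bound).** Fix $\beta>0$ and let $n$ be sufficiently large. If $\kappa\ge24$, $0<\varepsilon\le1/2$ and $\kappa/\varepsilon\ge n^{1/2+\beta}$, then
$$\mathsf Q(n,\kappa,\varepsilon)=\Omega_\beta\big(n^2\log(\kappa/\varepsilon)\big).$$

**Theorem 2 (upper bound).** Let $n\ge2$, $\kappa\ge1$, $0<\varepsilon\le1/2$ and $L=\log(n\kappa/\varepsilon)$. There is a randomized algorithm that makes $O(n^2L+nL^2)$ membership queries and, with probability at least $2/3$, returns $x\in K$ with $\langle c,x\rangle\ge\mathrm{OPT}-\varepsilon$.

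**Corollary 3.** Under the hypotheses of Theorem 1, if also $\kappa/\varepsilon\le2^n$, then
$$\mathsf Q(n,\kappa,\varepsilon)=\Theta_\beta\big(n^2\log(\kappa/\varepsilon)\big).$$
On Vempala's class $\mathcal K(n,Cn^{3/2})$, approximating $\mathrm{OPT}$ takes $\Theta(n^2\log n)$ queries under either of his guarantees, factor $2$ or additive error $n$. The same holds for factor $n^{1-\beta}$, for any fixed $\beta\in(0,1)$.

**Theorem 4 (sampling and volume).** Fix $\beta>0$, let $n$ be sufficiently large, and let $\kappa\ge n^{1/2+\beta}$. On $\mathcal K(n,\kappa)$, each of the following tasks requires $\Omega_\beta(n^2\log\kappa)$ queries in expectation:

- sampling within total variation distance $1/4$ of the uniform distribution;
- estimating the volume within a factor $2$ with probability at least $2/3$.

Theorem 2 also applies to a $1$-Lipschitz convex function $f$ on $B$, through the body $\{(x,t):x\in B,\ f(x)-f(0)-2\le t\le1\}$. At inverse-polynomial accuracy it minimizes $f$ with $O(n^2\log n)$ evaluations. Protasov's deterministic bound in this regime is $O(n^2\log^2n)$.

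Theorem 2 bounds queries only, not running time. Our hard bodies, unlike Vempala's, are not centrally symmetric.

### Ideas

As in [K, ZZQL], the hard instance hides the mean of the rows of a random matrix. As in [RV, V], we refine the transcript by the first violated row, which makes the rows conditionally independent. Giving that index to the algorithm reveals up to $\log n$ bits per query. We instead fix the binary transcript first and refine it afterwards. The refinement then comes from a fixed hyperplane arrangement. We show that in any such arrangement, the small cells that violate few inequalities have very little total volume.

The algorithm is a centre-of-gravity method that spends $O(n)$ queries, plus two binary searches, on each cut. This is too few to guarantee an accurate cut. We show that, with constant probability, a round nevertheless does one of three things. It yields a usable cut, or a useful change of metric, or a constant amount of information about the optimum.

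## 2. Standard facts

Logarithms are natural, $\mathrm h$ is differential entropy, and $C$ denotes absolute constants.

**(F1)** Urysohn's inequality [AGM]. A compact convex $E\subset\mathbb R^d$ has volume at most $(Cw/d)^d$, where $w=\mathbb E\max_{x\in E}\langle G,x\rangle$ for a standard Gaussian $G$.

**(F2)** The entropy power inequality [CT]. For independent $X_i\in\mathbb R^d$, we have $e^{2\mathrm h(\sum X_i)/d}\ge\sum e^{2\mathrm h(X_i)/d}$.

**(F3)** Independent sums and linear images preserve logconcavity. A logconcave density on $\mathbb R^d$ with entropy $\mathrm h$ is bounded by $e^{d-\mathrm h}$ [BM].

**(F4)** A real logconcave variable $\xi$ with mean $0$ and variance $1$ has density at most $1$, and $\Pr(|\xi|>t)\le e^{1-t}$ [LV].

**(F5)** If the $m\times m$ matrix $W$ has independent entries uniform on $[-\frac12,\frac12]$, then $\|W\|_{\rm op}/\sqrt m\to1/\sqrt3$ in probability [YBK].

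## 3. Small cells in hyperplane arrangements

In Sections 3 and 4, $m$ is sufficiently large and $Q=[-\frac12,\frac12]^m$. Given a list of affine functions, $\operatorname{lev}(x)$ is the number of them that are positive at $x$. For $w\in Q$, let $\operatorname{cell}(w)$ be the convex set of points of $Q$ at which exactly the same functions are positive.

**Lemma 5.** Let $1\le s\le d\le m$ and $N\le m^4$. Let $f_1,\dots,f_N$ be affine functions on $\mathbb R^d$ with unit gradients $z_j$. Write $D_J$ for the Gram determinant of $(z_j)_{j\in J}$. For $\rho,D>0$, let $E$ be the set of $x\in\sqrt mB^d$ for which some $s$-element set $J$ satisfies
$$D_J\ge D\qquad\text{and}\qquad|f_j(x)|\le\rho\quad(j\in J).$$
Then
$$\int_E2^{-\operatorname{lev}(x)}dx\le(C\log m)^{m/2}\,\rho^s/D.$$

*Proof.* Let $I\subseteq[N]$ contain an $s$-set $J$ with $D_J>0$. On the open convex set
$$\Omega_I=\{x:\|x\|<2\sqrt m,\ f_j(x)<2\rho\text{ for all }j\in I\}$$
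define the convex functions
$$\phi_J(x)=\tfrac12\log D_J-\sum_{j\in J}\log(3\rho-f_j(x)),\qquad\Phi_I=\max_J\phi_J.$$
The maximum is over all such $J\subseteq I$. Let $J(x)$ be the first maximizer in a fixed order, and put
$$T(x)=x+\rho\nabla\phi_{J(x)}(x)=x+\sum_{j\in J(x)}\frac{\rho}{3\rho-f_j(x)}\,z_j.$$

The vector $\nabla\phi_{J(x)}(x)$ is a subgradient of $\Phi_I$. Hence $\langle T(x)-T(y),x-y\rangle\ge\|x-y\|^2$, and $T$ is injective. On the Borel set $\{J(x)=J\}$, it agrees with a smooth injective map whose Jacobian is
$$\det\Big(I_d+\rho\sum_{j\in J}\frac{z_jz_j^\top}{(3\rho-f_j)^2}\Big)\ge\rho^sD_J\prod_{j\in J}(3\rho-f_j)^{-2}=\rho^se^{2\Phi_I}.$$

The image of $T$ lies in $2\sqrt mB^d+m\operatorname{conv}\{\pm z_j\}$. For this set, the quantity $w$ in (F1) is at most $2m+m\sqrt{2\log 2N}$. Since $(m/d)^d\le e^m$, a change of variables gives
$$\int_{\Omega_I}\rho^se^{2\Phi_I}\le(C\log m)^{m/2}.\tag{1}$$

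Following Clarkson and Shor [CS], take $I$ to be a uniformly random subset of $[N]$. Fix $x\in E$ with witness $J$. With probability at least $2^{-s-\operatorname{lev}(x)}$, the set $I$ contains $J$ and contains no $j\notin J$ with $f_j(x)>0$. In that case $x\in\Omega_I$, and
$$\rho^se^{2\Phi_I(x)}\ge\rho^sD(4\rho)^{-2s}=D(16\rho)^{-s}.$$
Average (1) over $I$ and absorb the factor $32^s$ into the constant. ∎

**Lemma 6.** For every $a\in(0,1]$ there is $\theta>0$ such that the following holds for large $m$. If $0<\delta\le m^{-a}$, then every list of at most $m^3\log(1/\delta)$ affine functions satisfies
$$\int_Q2^{-\operatorname{lev}(w)}\,\mathbf 1\{\operatorname{vol}\operatorname{cell}(w)\le\delta^m\}\,dw\le\delta^{\theta m}.$$

*Proof.* A list of $N$ functions defines at most $(N+1)^m$ cells of positive volume. If $\delta\le m^{-10}$, then $N+1\le\delta^{-1/2}$, and the integral is at most $\delta^{m/2}$.

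Assume now that $\delta>m^{-10}$. It suffices to prove the bound $m^{-\Omega_a(m)}$. Discard constant functions, and add the functions $\pm w_k-\frac12$ that define $Q$. This leaves the cells unchanged and does not increase levels on $Q$. We now have functions $\ell_1,\dots,\ell_N$ with $N\le m^4$.

For $w\in Q$ off all their zero sets, put $g_j=\nabla\ell_j/|\ell_j(w)|$. Apply Gram–Schmidt with pivoting. Starting from $U_0=\mathbb R^m$, let $j_i$ be the first index maximizing $\|P_{U_{i-1}}g_j\|$, where $P_U$ is orthogonal projection. Set
$$r_i=\|P_{U_{i-1}}g_{j_i}\|,\qquad e_i=P_{U_{i-1}}g_{j_i}/r_i,\qquad U_i=U_{i-1}\cap e_i^\perp.$$
Then $r_1\ge\dots\ge r_m\ge m^{-1/2}$. The last inequality holds because the cube constraints are in the list.

Every orthogonal projection of $Q$ has volume at most $e^m$. Indeed, $Q\subseteq\frac{\sqrt m}2B^m$, and $\operatorname{vol}(RB^d)\le e^{\pi R^2}$ for all $d$.

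*Step 1: small pivots give a large cell.* We claim that for $1\le s<m$,
$$\operatorname{vol}\operatorname{cell}(w)\ge\tfrac12\,m^{-s}(r_1\cdots r_s)^{-1}(r_s\log m)^{-(m-s)}.\tag{2}$$
The point $w+y$ is in the cell whenever $|\langle g_j,y\rangle|<1$ for all $j$. Choose $y=\sum y_ie_i$ uniformly from the box
$$|y_i|\le\frac1{2mr_i}\quad(i\le s),\qquad|y_i|\le\frac1{2r_s\log m}\quad(i>s).$$
Since $|\langle g_j,e_i\rangle|\le r_i$, the first $s$ coordinates contribute at most $1/2$ to $|\langle g_j,y\rangle|$. Since $\|P_{U_s}g_j\|\le r_s$, Hoeffding's inequality shows that the others contribute at least $1/2$ with probability at most $2e^{-(\log m)^2/2}$. A union bound over $j$ proves (2).

*Step 2: a crude bound on the pivots.* We claim that
$$\operatorname{vol}\{w:r_1\cdots r_s>m^{12s}\}\le e^mm^{-s}.\tag{3}$$
Fix the indices $j_1,\dots,j_s$. They determine $U_i$ and $e_i$ for $i\le s$. Put $t_i=\ell_{j_i}(w)/\|P_{U_{i-1}}\nabla\ell_{j_i}\|$.

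The map $w\mapsto(t_1,\dots,t_s,P_{U_s}w)$ is triangular with unit diagonal in orthonormal coordinates, so it preserves volume. Where these indices are the pivots, $|t_i|=1/r_i\le\sqrt m$. Summing over the indices,
$$\int_Q(r_1\cdots r_s)^{1/2}\le N^se^m\Big(\int_{-\sqrt m}^{\sqrt m}|t|^{-1/2}dt\Big)^s\le e^mm^{5s}.$$
Markov's inequality gives (3).

*Step 3: the pivots decay.* We claim that for $p,s\ge1$ with $p+s\le m$, and $R\ge1$,
$$\int_Q2^{-\operatorname{lev}}\,\mathbf 1\{r_p\le R,\ r_{p+s}>R^{3/4}\}\le m^{4p}(\log m)^mR^{-s/4}.\tag{4}$$
Fix $j_1,\dots,j_p$, and hence $U=U_p$. Fix also $P_{U^\perp}w$. On the resulting slice use the coordinate $x=P_Uw$. Discard the $\ell_j$ that are constant on the slice, and rescale the others to functions $f_j$ with unit gradients. Then $|f_j(x)|=1/\|P_Ug_j\|$.

On the event in (4), the set $J=\{j_{p+1},\dots,j_{p+s}\}$ satisfies
$$|f_j(x)|\le R^{-3/4}\quad(j\in J),\qquad D_J=\prod_{i=p+1}^{p+s}\frac{r_i^2}{\|P_Ug_{j_i}\|^2}\ge R^{-s/2}.$$
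Lemma 5 bounds the contribution of the slice by $(C\log m)^{m/2}R^{-s/4}$. Integrating over slices costs a factor $e^m$, and summing over indices costs $m^{4p}$. This proves (4).

*Step 4: iteration.* Put $\alpha_l=12(3/4)^l$. Let $k$ be the least integer with $\alpha_k\le a/4$, and set
$$q=\lceil20/\alpha_k\rceil,\qquad s_0=\Big\lfloor\frac{am}{52(1+q)^k}\Big\rfloor,\qquad s_l=(1+q)^ls_0.$$
Remove the sets in (3) for $s=s_0$ and $s=s_k$. For each $0\le l<k$, remove the set in (4) with $p=s_l$, $s=qs_l$ and $R=m^{\alpha_l}$. The integral of $2^{-\operatorname{lev}}$ over the removed sets is at most
$$(k+2)(\log m)^mm^{-s_0}=m^{-\Omega_a(m)}.$$

At every remaining point, $r_{s_0}\le m^{12}$, and by induction $r_{s_k}\le m^{a/4}$. Also $r_1\cdots r_{s_k}\le m^{12s_k}$ and $13s_k\le am/4$. By (2), the cell has volume at least
$$\tfrac12m^{-am/2}(\log m)^{-m}>m^{-am}\ge\delta^m.\qquad∎$$

## 4. The lower bounds

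### 4.1 Estimating the mean of the rows

Let $W$ have independent rows $w_1,\dots,w_m$, each uniform on $Q$, and put $v=\frac1m\sum_iw_i$. A *conjunction query* specifies two affine functions $\ell_i^\pm$ for each row. Its one-bit answer says whether $\ell_i^\pm(w_i)\le0$ for all $i$ and both signs.

**Proposition 7.** For every $a\in(0,1]$ there is $\theta'>0$ such that the following holds for large $m$ and $0<\eta\le m^{-a}$. An algorithm making at most $T\le\theta'm^2\log(1/\eta)$ conjunction queries outputs a point within distance $\eta$ of $v$ with probability at most $\eta^{m/4}$.

*Proof.* We may assume that the algorithm is a deterministic binary decision tree. Put $\delta=\sqrt\eta$, and take $\theta$ from Lemma 6 with exponent $a/2$.

Fix a leaf, and regard its queries as a fixed list. For any $W$, whether or not it reaches this leaf, let $J_i$ be the set of listed queries whose inequalities hold for rows $1,\dots,i-1$. Let $F_i$ and $\operatorname{lev}_i$ be the cell and level of $w_i$ for the row-$i$ functions of the queries in $J_i$.

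If $W'\in F_1\times\dots\times F_m$, induction on $i$ shows that $W'$ has the same $J_i$ and $F_i$ as $W$. So these products partition $Q^m$, and all answers to the list are constant on each part. A query contributes to the levels only at its first violated row, so $\sum_i\operatorname{lev}_i\le2T$.

Call $F_i$ *small* if its volume is at most $\delta^m$. Call a part *bad* if at least $m/2$ of its factors are small. Put $\Lambda=\delta^{-\theta m}$. The set $J_i$ depends only on earlier rows, so Lemma 6 gives
$$\mathbb E\big[2^{-\operatorname{lev}_i}\Lambda^{\mathbf 1\{F_i\text{ small}\}}\mid w_1,\dots,w_{i-1}\big]\le2.$$
The product of these variables therefore has expectation at most $2^m$. By Markov's inequality, the bad parts have total measure at most $4^T2^m\Lambda^{-m/2}$.

There are at most $2^T$ leaves. So, for small enough $\theta'$, the probability that $W$ lies in a bad part for its own leaf is at most
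$$8^T2^m\eta^{\theta m^2/4}\le\eta^{\theta m^2/8}.$$

Now condition on the leaf reached and on a part that is not bad. The output is fixed, and the rows are independent and uniform on convex sets. By (F2), $e^{2\mathrm h(\sqrt m\,v)/m}\ge\delta^2/2$. By (F3), the density of $\sqrt m\,v$ is at most $(4/\delta)^m$. A ball of radius $\eta\sqrt m$ has volume at most $(5\eta)^m$. The overall success probability is thus at most
$$\eta^{\theta m^2/8}+(20\sqrt\eta)^m\le\eta^{m/4}.\qquad∎$$

### 4.2 The hard bodies

Let $m=\lfloor n/2\rfloor$ and $A=W/\sqrt m$. Call $W$ *good* if $\|A\|_{\rm op}\le1$ and $\frac14\le\|v\|\le\frac13$. By Chebyshev's inequality, $\|v\|^2\to1/12$ in probability. With (F5), this shows that $W$ is good with probability $1-o(1)$.

Write points as $(x,z)\in\mathbb R^m\times\mathbb R^m$. The objective is the unit linear functional $t=m^{-1/2}\sum_ix_i$. For a parameter $\lambda\in[0,\frac13]$, put $b(t)=3(1-\lambda t)$, and define the convex set
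$$D(W,\alpha)=\{(x,z):\ \|x-Az\|_\infty\le b(t),\ \ \alpha\|z\|\le t+b(t)\}.$$
If $n$ is odd, take its product with $[-1,1]$.

For a small parameter $\Delta>0$, put $\alpha_W=\Delta\lfloor\|v\|/\Delta\rfloor$ and $D_W=D(W,\alpha_W)$. For good $W$ we have $\frac15\le\alpha_W\le\frac13$. We also have $B\subseteq D_W$, because $b(t)\ge2$ on $B$. Finally, the vector $\omega=(Av,v)/\|v\|^2$ has norm less than $6$, and at $\omega$,
$$t=1,\qquad x-Az=0,\qquad\alpha_W\|z\|\le1.\tag{5}$$

**Proposition 8.** Fix $\beta>0$, let $n$ be large, and let $\Delta\le n^{-1/2-\beta}$. Let $E_1\subseteq E_2$ be fixed sets such that $t>0$ and $1/t-\lambda\le\Delta$ on $E_2\setminus E_1$. Put $K_j=D_W\cap E_j$.

Suppose that, for every good $W$, an algorithm run with the same coins on $K_1$ and $K_2$ gives different outputs with probability at least $1/3$. Then for some good $W$, with probability at least $1/4$, it makes $\Omega_\beta(n^2\log(1/\Delta))$ queries on $K_1$.

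*Proof.* Let $W$ be good, write $\alpha=\alpha_W$, and take a point of $K_2\setminus K_1$. At this point $0\le b\le3\Delta t$, and
$$|t-\langle v,z\rangle|=m^{-1/2}\Big|\sum_i(x-Az)_i\Big|\le\sqrt m\,b\le t/2.$$
Hence $\|z\|\ge3t/2$ and $\alpha\|z\|\le\langle v,z\rangle+2\sqrt m\,b$. With $\hat z=z/\|z\|$, this gives $\langle v,\hat z\rangle\ge\alpha-4\sqrt m\Delta$. Therefore
$$\|v-\alpha\hat z\|^2\le\|v\|^2-\alpha^2+8\alpha\sqrt m\Delta\le4\sqrt m\Delta\le\eta^2,\qquad\eta:=\Delta^{\beta/(2+4\beta)}.\tag{6}$$

Let $T=\Theta_\beta(n^2\log(1/\Delta))$ be the query budget of Proposition 7 for this $\eta$. Fix a multiple $\alpha$ of $\Delta$ in $[\frac15,\frac13]$ and an index $i\le T$. For fixed $\alpha$, a membership query to $D(W,\alpha)\cap E_1$ is answered by one conjunction query.

So we obtain an estimator of $v$ by running the algorithm on this set and reporting $\alpha\hat z$ for its $i$-th query. It succeeds with probability at most $\eta^{m/4}$. Take a union bound over $\alpha$ and $i$, and use (6). The probability that $W$ is good and one of the first $T$ queries lies in $K_2\setminus K_1$ is at most $T\eta^{m/4}/\Delta=o(1)$.

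The two runs agree until they query a point of $K_2\setminus K_1$. Hence, with probability at least $1/3-o(1)$, the matrix $W$ is good and the run on $K_1$ makes more than $T$ queries. Averaging over good $W$ finishes the proof. ∎

**Proof of Theorem 1.** Let $h_2=\kappa/6$ and $1\le h_1<h_2$. Take
$$\lambda=\frac1{h_2},\qquad\Delta=\frac1{h_1}-\frac1{h_2},\qquad E_2=\kappa B,\qquad E_1=\kappa B\cap\{t\le h_1\}.$$
For good $W$, both bodies lie in $\mathcal K(n,\kappa)$. On $D_W$ we have $b\ge0$, so $t\le h_2$. By (5), $h_j\omega\in K_j$. Thus the optimum over $K_j$ is exactly $h_j$.

Choose $h_1=(1-\frac32\varepsilon)h_2$. No output is valid for both bodies, so a correct algorithm gives different outputs with probability at least $1/3$. Also $\Delta\le36\varepsilon/\kappa$. Apply Proposition 8 with $\beta/2$ in place of $\beta$. ∎

**Proof of Corollary 3.** The upper bounds follow from Theorem 2, since $\mathrm{OPT}\ge1$. Theorem 1 gives the lower bound for relative error $\varepsilon$, including factor $2$. For $\kappa=Cn^{3/2}$, use the pair above with $h_1=h_2/4$ for additive error $n$, and with $h_1=h_2/(2n^{1-\beta})$ for factor $n^{1-\beta}$. In both cases $\Delta=O(n^{-1/2-\beta})$. ∎

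**Proof of Theorem 4.** Take
$$\lambda=0,\qquad h_2=\kappa/20,\qquad h_1=h_2/200,\qquad\Delta=1/h_1,\qquad E_j=\{t\le h_j\}.$$
On $K_2$ we have $\|z\|\le5(h_2+3)$ and $\|x\|\le\|z\|+3\sqrt m$. So both bodies lie in $\mathcal K(n,\kappa)$.

By (5), $D_W+s\omega\subseteq D_W$ for $s\ge0$. The volume of the slice of $D_W$ at height $t$ is therefore nondecreasing in $t$. It vanishes for $t<-3$. Hence
$$\frac{\operatorname{vol}K_1}{\operatorname{vol}K_2}\le\frac{h_1+3}{h_2+3}\le\frac1{100}.$$
No volume estimate is valid for both bodies. The two outputs of a sampler differ with probability at least $0.99-2\cdot\frac14>\frac13$. Apply Proposition 8 with $\beta/2$. ∎

## 5. Tools for the upper bound

Put $\Pi=n\kappa/\varepsilon\ge4$, so that $L=\log\Pi$. Put $\rho=\varepsilon/(4\kappa)$, and let $x^*$ be a maximizer over $K$. A *solution* is a point of $K$ with value at least $\mathrm{OPT}-\varepsilon$.

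An *$\eta$-comparison* for a vector $g$ takes a unit vector $u$ and a number $\tau$. It reports whether $\langle g,u\rangle\ge\tau$, and it may err only when $|\langle g,u\rangle-\tau|\le\eta$.

### 5.1 One membership query gives one comparison

As in [LSV], we use the fact that the gauge of $K$ is almost linear near a random point.

**Lemma 9.** Let $\eta=\Pi^{-k}$ for a constant $k\ge1$. There is a randomized procedure, all of whose queries lie in a fixed finite set $\mathcal G$, with the following property. Given a unit vector $\mu$ with $\langle c,\mu\rangle\ge1/(4\kappa)$, it makes $O(L)$ queries. Outside an exceptional event of probability at most $\eta$, either it has queried a solution, or there is a vector $g$ such that:

1. $\rho\le\|g\|\le2\kappa$ and $|\langle g,\mu\rangle|\le\eta$;
2. $\langle g,y\rangle\le0$ for all $y\in x^*+\rho B$;
3. every $\eta$-comparison for $g$ can be made with at most one further query in $\mathcal G$.

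*Proof.* Let $f$ be the gauge of $K$. It is convex, positively homogeneous and $1$-Lipschitz. Put $\gamma=\eta\Pi^{-10}$ and $s=\gamma^3$. Let $\mathcal G$ be a finite $\gamma^5$-net of $4\kappa B$, and round every query to $\mathcal G$. A query at $p\in4\kappa B$ then decides whether $f(p)\le1$, unless $|f(p)-1|\le\gamma^5$.

Choose $x$ uniformly from $\mu+[-\gamma,\gamma]^n$. Then $\langle c,x\rangle\ge1/(8\kappa)$. With $e_i$ the standard basis, put
$$S(x)=\sum_i\big(f(x+se_i)+f(x-se_i)-2f(x)\big).$$
Every term is nonnegative. The integral of the $i$-th term over $x_i$ telescopes to two boundary terms, each at most $s^2$. Thus $\mathbb ES\le ns^2/\gamma=n\gamma^5$. The exceptional event is $S(x)>\gamma^4$. It has probability at most $n\gamma\le\eta$.

Assume it does not occur, and let $a$ be a subgradient of $f$ at $x$. Then $\|a\|\le1$, $\langle a,x\rangle=f(x)$ and $\langle a,\cdot\rangle\le f$. The nonnegative convex function $f-\langle a,\cdot\rangle$ is at most $S(x)$ at each point $x\pm se_i$. Hence
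$$0\le f(y)-\langle a,y\rangle\le\gamma^4\qquad\text{whenever }\|y-x\|_1\le s.\tag{7}$$

Put $b=\langle c,x\rangle/f(x)\in(0,\kappa]$ and $g=ba-c$. Then $\langle g,x\rangle=0$ and $\|g\|\le2\kappa$, so $|\langle g,\mu\rangle|\le\eta$.

Binary search on the ray through $x$ finds a point $p$ with $|f(p)-1|\le2\gamma^5$ whose rounding lies in $K$. The known number $\hat b=\langle c,p\rangle$ satisfies $|\hat b-b|\le2\kappa\gamma^5$. If the rounded point is not a solution, then $b\le\mathrm{OPT}-\varepsilon/2$. In that case
$$\langle g,x^*\rangle\le b-\mathrm{OPT}\le-\varepsilon/2.$$
This gives $\|g\|\ge\rho$ and property 2.

For property 3 we may assume $|\tau|\le2\kappa$, since otherwise the answer is known. Put $y=x+(s/n)u$ and $d=\langle c,y\rangle+s\tau/n$. The number $d$ is within a factor $1.1$ of $\langle c,x\rangle$. Query the point $y'=\hat by/d\in4\kappa B$. By (7),
$$d\,(f(y')-1)=\hat bf(y)-\langle c,y\rangle-\frac{s\tau}n=\frac sn\big(\langle g,u\rangle-\tau\big)+e,\qquad|e|\le2\kappa\gamma^4.$$
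The answer gives the sign of $\langle g,u\rangle-\tau$ unless this difference is at most $3n\kappa\gamma\le\eta$ in absolute value. ∎

### 5.2 Estimating a vector with a codebook

The next lemma estimates $g$ with an error much smaller than its distance from a given finite set.

**Lemma 10.** Let $\mathcal N\subset\mathbb R^n$ be finite and nonempty, and let $0<\Delta_0\le G$. Put $\delta=10^{-5}$ and $\sigma_0=\delta\Delta_0/(130\sqrt n)$. Suppose that $\|g\|\le G$, and that $\eta$-comparisons for $g$ are available with $0<\eta\le\sigma_0/(4n)$.

There is a randomized procedure that makes $O(n+\log|\mathcal N|+\log(G/\eta))$ comparisons. It either aborts, or returns $Y\in\mathbb R^n$ and $\sigma\ge\sigma_0$ with $\|Y-g\|\le\sigma\sqrt n$. Moreover:

1. For every fixed $u\in B$, $\ \mathbb E\big[\mathbf 1_{\rm return}\,|\langle Y-g,u\rangle|/\sigma\big]\le1$.
2. With probability at least $1/320$, it returns with $\sigma\sqrt n\le\delta\Delta$, where $\Delta=\max\{\operatorname{dist}(g,\mathcal N),\Delta_0\}$.

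*Proof.* *Stage 1: find a nearby codeword.* We use multiplicative weights [LW]. Give every codeword weight $1$, and run $T=\lceil16\log|\mathcal N|\rceil+1$ steps.

In step $t$, draw a codeword $y_t$ with probability proportional to its weight, and draw a uniform unit vector $u$. Compare $\langle g,u\rangle$ with $\tau=\langle y_t,u\rangle$. If the answer is "$\ge$", halve the weight of every $y$ with $\langle y,u\rangle\le\tau$. Otherwise halve the weight of every $y$ with $\langle y,u\rangle\ge\tau$.

We use two bounds, valid for fixed vectors $p\ne0$ and $q$:
$$\Pr(|\langle p,u\rangle|\le\eta)\le\frac{\eta\sqrt n}{\|p\|},\qquad\Pr(|\langle p,u\rangle|\le|\langle q,u\rangle|)\le\frac{\|q\|}{\|p\|}.$$
The first is the usual bound for a spherical band. For the second, assume $\|q\|<\|p\|$. The probability is the angle between $p-q$ and $p+q$ divided by $\pi$, and this angle is at most $2\arcsin(\|q\|/\|p\|)$.

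Put $\phi_t=\mathbb E\min\{1,\Delta/\|y_t-g\|\}$. By the first bound, the answer in step $t$ is wrong with probability at most $\phi_t$. Let $y^*$ be a codeword nearest to $g$. A correct answer halves its weight only if $|\langle y_t-g,u\rangle|\le|\langle y^*-g,u\rangle|$. So its weight is halved with probability at most $2\phi_t$.

Next, let $y$ be an independent draw from the same weights as $y_t$. Given the weights and $u$, the numbers $\langle y-g,u\rangle$ and $\langle y_t-g,u\rangle$ are independent and identically distributed. With probability at least $1/4$, both are positive or both are nonpositive, and the first is at least as large in absolute value. In that case a correct answer halves the weight of $y$. So the expected fraction of weight that is halved is at least $1/4-\phi_t$.

Comparing the logarithm of the final weight of $y^*$ with that of the total weight gives
$$-2\log2\sum_t\phi_t\le\log|\mathcal N|-\tfrac12\sum_t\big(\tfrac14-\phi_t\big).$$
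Hence the average of the $\phi_t$ is at least $1/32$. Let $\bar y=y_t$ for a uniformly random $t$. Then $d:=\|\bar y-g\|\le64\Delta$ with probability at least $1/64$.

*Stage 2: estimate $d$.* Draw a standard Gaussian vector $u$. By binary search, estimate $\langle g-\bar y,u\rangle$ to within $2\eta\|u\|$. Let $\hat d$ be the absolute value of the estimate plus $\Delta_0$.

With probability at least $0.27-1/16>1/5$, both $d\le|\langle g-\bar y,u\rangle|\le2d$ and $\|u\|\le4\sqrt n$. Then $d\le\hat d\le2d+2\Delta_0$. So, with probability at least $1/320$ over the two stages,
$$d\le\hat d\le130\Delta.\tag{8}$$
Set $\sigma=\delta\hat d/(130\sqrt n)\ge\sigma_0$.

*Stage 3: quantize.* For each coordinate $i$, take a grid of spacing $\sigma$ with an independent uniform offset. Start at the grid point nearest to $\bar y_i$ and compare $g_i$ with it. Move one step in the indicated direction, and repeat until the answer changes. Let $Y_i$ be the midpoint of the last step. Then $|Y_i-g_i|\le\sigma/2+\eta\le\sigma$.

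All coordinates together need at most $\sqrt n\,d/\sigma+4n$ comparisons. Abort if the count exceeds $130n/\delta+4n$. Under (8) there is no abort, which proves statement 2.

Let $Y_i^0$ be the midpoint of the grid interval that contains $g_i$. Given the first two stages, the errors $Y_i^0-g_i$ are independent and uniform on $[-\sigma/2,\sigma/2]$. We have $Y_i\ne Y_i^0$ only if a grid point is within $\eta$ of $g_i$. This has probability at most $2\eta/\sigma$, and the difference is then $\sigma$. Hence the conditional expectation of $\mathbf 1_{\rm return}|\langle Y-g,u\rangle|$ is at most $\sigma/\sqrt{12}+2n\eta\le\sigma$. This proves statement 1. ∎

### 5.3 A small codebook

Let $\nu$ be a probability measure on the unit sphere of $\mathbb R^n$. Define $\mathcal Y(\nu)$ as the set of $y\in\mathbb R^n$ for which some probability measure $\nu'$ satisfies
$$D_{\rm KL}(\nu'\|\nu)\le1,\qquad\mathbb E_{\nu'}UU^\top\succeq\frac{I}{4n},\qquad\mathbb E_{\nu'}|\langle y,U\rangle|\le1.\tag{9}$$

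**Lemma 11.** The set $\mathcal Y(\nu)$ can be covered by $e^{18n}$ balls of radius $\sqrt n$.

*Proof.* Write $\det\mathbf U=\det(U_1,\dots,U_n)$, and define
$$q(y)=\mathbb E_{\nu^{\otimes n}}\Big[|\det\mathbf U|\prod_ie^{-|\langle y,U_i\rangle|}\Big].$$
A linear change of variables gives $\int q\le2^n$.

Fix $y\in\mathcal Y(\nu)$ with witness $\nu'$. Put $f=d\nu'/d\nu$ and $\Sigma=\mathbb E_{\nu'}UU^\top$. Expanding the determinant gives
$$\mathbb E_{\nu'^{\otimes n}}(\det\mathbf U)^2=n!\det\Sigma\ge(4e)^{-n}.$$
Let $\mathbb Q$ be the probability measure with density proportional to $(\det\mathbf U)^2$ with respect to $\nu'^{\otimes n}$. The same expansion, with one vector fixed, shows that each marginal of $\mathbb Q$ has density $u^\top\Sigma^{-1}u/n\le4$ with respect to $\nu'$.

Since $|\det\mathbf U|\le1$, every $y'$ satisfies
$$q(y')\ge(4e)^{-n}\,\mathbb E_{\mathbb Q}\prod_i\frac{e^{-|\langle y',U_i\rangle|}}{f(U_i)}.$$
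Also $\mathbb E_{\nu'}(\log f)_+\le D_{\rm KL}(\nu'\|\nu)+1/e\le2$. By Jensen's inequality,
$$\log q(y')\ge-n\log(4e)-4n\big(2+\mathbb E_{\nu'}|\langle y',U\rangle|\big).$$

For $y'$ uniform in $y+\frac{\sqrt n}2B$, the mean of $\mathbb E_{\nu'}|\langle y',U\rangle|$ is at most $3/2$. This ball contains a unit cube. By Jensen's inequality again, the integral of $q$ over it is at least $e^{-17n}$. So a subset of $\mathcal Y(\nu)$ with pairwise distances greater than $\sqrt n$ has at most $2^ne^{17n}$ points. A maximal such subset gives the cover. ∎

## 6. Proof of Theorem 2

### 6.1 Reduction to a known prior

All queries will lie in the finite set $\mathcal G$, and the output will be the best queried point that lies in $K$. For fixed $c$ and a fixed query budget, there are finitely many such decision trees. Two bodies are equivalent if the same trees succeed on them, so there are finitely many equivalence classes. By von Neumann's minimax theorem, it suffices to succeed with probability $2/3$ when $K$ is drawn from an arbitrary known, finitely supported prior.

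Fix such a prior, and a maximizer $x^*(K)$ for each body. Put
$$X=x^*(K)+\rho Z,$$
where $Z$ is uniform in $B$ and independent of everything else. Then $\|X\|\le2\kappa$, and $X$ lies in the convex cone
$$\mathcal C=\{y:\langle c,y\rangle\ge\|y\|/(4\kappa)\}.$$

Set
$$\zeta=\Big(\frac{\rho}{1000n^2\kappa}\Big)^2,\qquad\Gamma=\sqrt{3/\zeta},\qquad G=2\kappa\Gamma,\qquad\Delta_0=\rho/n.$$
Take $\delta$ and $\sigma_0$ from Lemma 10. Let $\eta=\Pi^{-k}$, where the absolute constant $k$ is large enough that $\Gamma\eta\le\sigma_0/(4n)$.

Each round begins with a call to Lemma 9. For the analysis, a *referee* who knows $K$ then stops the process if a solution has been queried or the exceptional event has occurred.

The *history* consists of the coins used, the oracle's answers and the referee's decisions. Given any history, the law of $X$ is a mixture of uniform laws on balls of radius $\rho$.

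The actual algorithm does not need the referee. It computes all conditional laws assuming that the referee has not stopped it, and it halts if no body is consistent with that assumption. It agrees with the analysed process until the referee stops.

### 6.2 The algorithm

The state has two components:

- A positive definite matrix $M$ with condition number at most $\Gamma^2$. Initially $M=I$. Write $\|x\|_M=(x^\top Mx)^{1/2}$.
- A continuous, convex, positively homogeneous function $V$ on $\mathcal C$ with $\int_{\mathcal C}e^{-V}<\infty$. Initially $V(x)=\|x\|$.

Finiteness of the integral forces $V\ge0$, and $V>0$ almost everywhere. Define the convex function
$$\psi(t)=t+t_+=3t_+-|t|.$$
One round consists of three steps.

**Step 1: choose a point.** Let $\pi$ be the density proportional to $e^{-V}$ on $\mathcal C$. Let $\mu$ be the unit vector in the direction of its mean. Apply Lemma 9 to $\mu$. If the referee does not stop, we have comparisons for a vector $g$.

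Put $H=(M/\|M\|_{\rm op})^{1/2}$ and
$$U=\frac{HX}{\|HX\|},\qquad\tilde\mu=\frac{H\mu}{\|H\mu\|},\qquad\tilde g=H^{-1}g.$$
Then $\Gamma\eta$-comparisons for $\tilde g$ are available, and
$$\rho\le\|\tilde g\|\le G,\qquad|\langle\tilde g,\tilde\mu\rangle|\le\sigma_0,\qquad\langle\tilde g,U\rangle\le0.\tag{10}$$

**Step 2: estimate the cut.** Let $\nu$ be the law of $U$ given the history. Let $\mathcal N_0$ be the set of centres of the cover of $\mathcal Y(\nu)$ from Lemma 11. Put
$$\mathcal N=\{0\}\cup\bigcup_s s\,\mathcal N_0,$$
where $s$ runs over the powers of two in $[\sigma_0,8000G]$. Apply Lemma 10 to $\tilde g$.

If it returns $(Y,\sigma)$, put $Y'=PY$, where $P$ is the projection onto $\tilde\mu^\perp$. In either case, let $\nu'$ be the law of $U$ given the new history.

**Step 3: update.** The history determines the following events.

- **(A)** Some unit vector $u$ has $\mathbb E_{\nu'}\langle u,U\rangle^2<1/(4n)$.
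- **(B)** The procedure returned, $Y'\ne0$, and $\mathbb E_{\nu'}\psi(\langle Y',U\rangle)\le0$.
- **(C)** $D_{\rm KL}(\nu'\|\nu)>1$.

If (A) holds, replace $M$ by
$$M'=M+M^{1/2}uu^\top M^{1/2}+\zeta\|M\|_{\rm op}I.$$
Its condition number is at most $3/\zeta=\Gamma^2$.

Otherwise, if (B) holds, let $\xi(x)$ be the positive multiple of $\langle Y',Hx\rangle$ that has variance $1$ under $\pi$. Replace $V$ by $V+\lambda_0\psi(\xi)$, where $\lambda_0>0$ is a small absolute constant chosen in Lemma 13.

In all other cases, leave the state unchanged.

Since $\log|\mathcal N|=O(n+\log L)$, a round uses $O(n+L)$ membership queries.

### 6.3 A round makes progress with constant probability

**Lemma 12.** Given any history at which Step 2 begins, at least one of (A), (B), (C) occurs with probability at least $1/640$.

*Proof.* When the procedure returns, (10) gives
$$\|Y'-\tilde g\|\le2\sigma\sqrt n,\qquad\langle Y',U\rangle\le|\langle Y-\tilde g,PU\rangle|+\sigma.$$
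The fresh coins of Step 2 are independent of $(K,Z)$. Statement 1 of Lemma 10, applied conditionally on $(K,Z)$, therefore yields
$$\mathbb E\big[\mathbf 1_{\rm return}\,\mathbb E_{\nu'}\langle Y',U\rangle_+/\sigma\big]\le2.$$
Combine Markov's inequality with statement 2. With probability at least $1/640$, the procedure returns and
$$\mathbb E_{\nu'}\langle Y',U\rangle_+\le1280\sigma,\qquad\sigma\sqrt n\le\delta\Delta,\tag{11}$$
where $\Delta=\max\{\operatorname{dist}(\tilde g,\mathcal N),\Delta_0\}\le G$.

Suppose that (11) holds and none of the three events occurs. As (B) fails,
$$\mathbb E_{\nu'}|\langle Y',U\rangle|\le3\,\mathbb E_{\nu'}\langle Y',U\rangle_+\le3840\sigma.$$
Choose a power of two $s\in[4000\sigma,8000\sigma]$. It is one of the scales in $\mathcal N$. As (A) and (C) fail, $\nu'$ satisfies (9) for $y=Y'/s$. Hence
$$\operatorname{dist}(\tilde g,\mathcal N)\le s\sqrt n+2\sigma\sqrt n\le8002\,\sigma\sqrt n.$$

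The failure of (A) also gives
$$\frac{\|Y'\|^2}{4n}\le\mathbb E_{\nu'}\langle Y',U\rangle^2\le3840\,\sigma\|Y'\|.$$
So $\Delta_0\le\|\tilde g\|/n\le15362\,\sigma$. Together with (11), these bounds give
$$\Delta\le16000\,\sigma\sqrt n\le0.16\,\Delta,$$
a contradiction. ∎

### 6.4 The total progress is bounded

**Lemma 13.** Over any fixed number of rounds, the expected number of rounds in which (A), (B) or (C) occurs is $O(nL)$. The constant does not depend on $k$.

*Proof.* *Event (C).* At the start of Step 2, $U$ is a known function of $X$. By data processing and the chain rule, the expected sum of $D_{\rm KL}(\nu'\|\nu)$ over all rounds is at most the mutual information between $X$ and the final history. That history is independent of $X$ given $K$. The sum is therefore at most
$$I(X;K)=\mathrm h(X)-\mathrm h(\rho Z)\le n\log(2\kappa/\rho)=O(nL).$$

*Events (A) and (B).* Define
$$\ell(x)=\frac{V(x)}{\|x\|_M}+\log\int_{\mathcal C}e^{-V}+2n\log\|x\|_M-\tfrac12\log\det M,$$
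and let $\Psi=\mathbb E[\ell(X)\mid\text{history}]$. Initially,
$$\Psi\le1+\log(n!\operatorname{vol}B)+2n\log(2\kappa)=O(nL).$$
Observations do not change the expectation of $\Psi$. It suffices to show that $\Psi\ge-O(nL)$ always, and that every update lowers $\Psi$ by an absolute constant.

*The lower bound on $\Psi$.* For every $r>0$,
$$V(x)/r+n\log r\ge n+n\log(V(x)/n).$$
Also $\int_{\mathcal C}e^{-V}=n!\operatorname{vol}\{V\le1\}$ and $n!\ge(n/e)^n$. By homogeneity,
$$\ell(x)\ge\log\operatorname{vol}\{y\in\mathcal C:V(y)\le V(x)\}+\log\operatorname{vol}\{y:\|y\|_M\le\|x\|_M\}-\log\operatorname{vol}B.$$

Given the history, $X$ has density at most $1/v_0$, where $v_0=\operatorname{vol}(\rho B)$. So for any measurable function $F$ determined by the history,
$$\Pr\big(\operatorname{vol}\{F\le F(X)\}\le tv_0\big)\le t.$$
Integrating gives $\mathbb E\log\operatorname{vol}\{F\le F(X)\}\ge\log v_0-1$. Hence
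$$\Psi\ge2(\log v_0-1)-\log\operatorname{vol}B\ge-O(nL).$$

*An update of $M$.* We have $M'\succeq M$ and $\det M'\ge2\det M$. The term $V(X)/\|X\|_M$ does not increase, since $V\ge0$. If $e$ is a top unit eigenvector of $M$, then
$$\frac{\|X\|_{M'}^2}{\|X\|_M^2}\le1+\langle u,U\rangle^2+\frac{4\zeta\kappa^2}{\langle e,X\rangle^2}.$$
The conditional density of $\langle e,X\rangle$ is at most $n/\rho$. Also $\int_{\mathbb R}\log(1+a^2/t^2)\,dt\le7a$ for $a>0$. So $\Psi$ changes by at most
$$\frac14+\frac{14n^2\kappa\sqrt\zeta}{\rho}-\frac{\log2}2<-0.08.$$

*An update of $V$.* The change in $V(X)/\|X\|_M$ is a fixed positive multiple of $\psi(\langle Y',U\rangle)$. By (B), its conditional expectation is at most zero.

The term $\log\int e^{-V}$ changes by $\log\mathbb E_\pi e^{-\lambda_0\psi(\xi)}$. Since $Y'\perp H\mu$, the variable $\xi$ has mean zero under $\pi$. It is logconcave with variance $1$, so (F4) gives
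$$\mathbb E_\pi\psi(\xi)=\tfrac12\mathbb E_\pi|\xi|\ge\tfrac18.$$
Use $e^{-t}\le1-t+t^2e^{|t|}$, the bound $|\psi(\xi)|\le2|\xi|$, and the tail estimate in (F4). For $\lambda_0\le1/4$ they give
$$\mathbb E_\pi e^{-\lambda_0\psi(\xi)}\le1-\lambda_0/8+C\lambda_0^2.$$
Choose $\lambda_0$ so that this is at most $1-\lambda_0/16$. The integral stays finite, and $\Psi$ drops by at least $\lambda_0/16$. ∎

### 6.5 Conclusion

By Lemmas 12 and 13, the expected number of rounds that reach Step 2 is at most $C_1nL$, for an absolute constant $C_1$. Run $R=\lceil10C_1nL\rceil$ rounds. By Markov's inequality, the referee stops the process with probability at least $0.9$.

For large enough $k$, the probability of any exceptional event is at most $R\eta\le0.1$. So a solution is queried with probability at least $0.8$. The total number of queries is
$$R\cdot O(n+L)=O(n^2L+nL^2).$$
The minimax reduction of Section 6.1 completes the proof of Theorem 2. ∎
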